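\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}\setlist{nosep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\restate}[2]{\medskip\noindent\textbf{#1.} \emph{#2}\medskip}

\newcommand{\s}{\mathfrak S}
\newcommand{\us}{\overline{\mathfrak S}}
\newcommand{\K}{\mathfrak K}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\bW}{\mathbf W}
\newcommand{\bV}{\mathbf V}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\br}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\stab}{Stab}
\DeclareMathOperator{\supp}{supp}
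\DeclareMathOperator{\Top}{top}

\title{Quasiisometric Rigidity of Hierarchically Hyperbolic Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group is an HHG if and only if it is an HHS with the bounded domain dichotomy and an invariant coarse median. The proof equips every HHG with a canonical structure that depends only on its median.

We then show that every quasiisometry between HHGs induces an isomorphism of canonical structures away from the quasilines: it preserves product regions and commutes with the projections to all other hyperbolic spaces. It follows that every group quasiisometric to an HHG with no quasiline domain is an HHG. By an example of Petyt--Spriano, the condition on quasilines cannot be dropped.
\end{abstract}

\section{Introduction}

A hierarchically hyperbolic structure describes a space through its projections to a family of hyperbolic spaces, indexed by a set of \emph{domains}. Behrstock--Hagen--Sisto extracted the notion from the geometry of mapping class groups and right-angled Artin groups \cite{BHS17,BHS19}. Such a structure can be pulled back along any quasiisometry, so whether a group is a hierarchically hyperbolic \emph{space} (HHS) depends only on its geometry. A hierarchically hyperbolic \emph{group} (HHG) must also permute its domains, and for this geometry is not enough. Petyt--Spriano proved that the $(3,3,3)$ triangle group is not an HHG, although it is virtually $\Z^2$ \cite{PS23}. Their tool is a feature shared by all HHG structures: the maximal unbounded domains, or \emph{eyries}, are pairwise orthogonal.

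That work leaves two basic questions. What exactly separates HHGs from groups that are merely HHSs? And how much of the hierarchy of a general HHG is determined by its quasiisometry type? Both are complicated by the abundance of structures on a single group. Each structure has an associated \emph{coarse median}, and even this can vary: Mangioni has produced a continuum of coarse medians on mapping class groups \cite{Man26}.

The goal of this paper is to answer both questions. In short, the only obstruction to being an HHG is the median, and the only part of the hierarchy that a quasiisometry can disturb consists of quasilines.

\medskip
\noindent\textbf{The canonical structure.}
An HHG preserves its median, and it satisfies the \emph{bounded domain dichotomy}, meaning that its bounded domains are uniformly bounded. Our first result is the converse. No action on the set of domains is assumed.

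\restate{Theorem~\ref{thm:canonical} (Short version)}{A finitely generated group is an HHG if and only if it has an HHS structure with the bounded domain dichotomy whose median is invariant. In that case it has a canonical HHG structure, which depends only on the median.}

This also says something about groups already known to be HHGs. The canonical domains are closed under intersections and orthogonal complements, and their stabilisers act coboundedly on their product regions. Conditions of this kind (wedges, clean containers, cobounded product regions) are often imposed as extra hypotheses; see \cite{ABD21,HMS23}, for example. They can always be arranged without changing the median.

\medskip
\noindent\textbf{Quasiisometries.}
Call an unbounded canonical domain a \emph{line} if its hyperbolic space is a quasiline, and \emph{bushy} otherwise. Our main theorem applies to every pair of HHGs.

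\restate{Theorem~\ref{thm:rigid} (Short version)}{Let $f:G\to G'$ be a quasiisometry between HHGs, equipped with canonical structures. There is a bijection $\W\mapsto\W'$ between bushy domains that preserves nesting and orthogonality. The map $f$ sends the product region of $\W$ uniformly close to that of $\W'$, and it descends to a uniform quasiisometry $\C\W\to\C\W'$.}

Lines have to be excluded, as rotations of $\R^2$ show. When there are none, the theorem shows that $f$ preserves the median, and Theorem~\ref{thm:canonical} applies.

\restate{Corollary~\ref{cor:invariance}}{Let $G$ be an HHG in which no domain is a quasiline. Then every finitely generated group quasiisometric to $G$ is an HHG, and all HHG structures on $G$ have the same median.}

For instance, this applies to graph products of nonelementary hyperbolic groups, with the structures of \cite{BR22}. For arbitrary HHGs we deduce that maximal product regions, and the decomposition given by the eyries, are preserved by quasiisometries (Corollary~\ref{cor:products}).

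Results like Theorem~\ref{thm:rigid} were known for particular groups or for particular levels of the hierarchy. For mapping class groups they are part of quasiisometric rigidity \cite{BKMM12,Bow18}. Behrstock--Hagen--Sisto obtain induced maps on domains from their quasiflats theorem, under combinatorial hypotheses modelled on mapping class groups \cite{BHS21}. Huang \cite{Hua17} and Oh \cite{Oh22} obtain invariant subcomplexes in cubical settings. Goldsborough--Hagen--Petyt--Sisto \cite{GHPS23} treat the top-level hyperbolic space of \cite{ABD21} for well-behaved HHGs. For products there are the splitting theorem of Kapovich--Kleiner--Leeb \cite{KKL98} and the theorem of Fioravanti--Sisto that a product of bushy hyperbolic spaces has a unique coarse median \cite{FS25}. The new difficulties in a general HHG are that product regions need not contain top-dimensional flats, and that Euclidean and branching directions can be mixed in any way.

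\medskip
\noindent\textbf{Methods.}
The canonical domains are the sets of unbounded domains that equal their double orthogonal complement. This is a coarse version of the hyperclosure of Hagen--Susse \cite{HS20}, and our proof of cofiniteness follows an idea of theirs. The main point is to bound the length of chains when the group does not act on the given domains.

For Theorem~\ref{thm:rigid} we study homeomorphisms of asymptotic cones. We detect maximal flats of all dimensions by local homology, using the full support condition of Huang--Kleiner--Stadler \cite{HKS22} and Bowditch's approximation by finite cube complexes \cite{Bow18}. Near each point these flats decompose into chambers, much as in a Euclidean building, and we recover the domains from the way the chambers meet. This is the most technical part of the paper, and it is postponed to Section~\ref{sec:cones}.

\section{Background}\label{sec:background}

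We use the definitions of HHS and HHG from \cite[Def.~1.1, 1.21]{BHS19}, with the conventions of \cite[\S2]{PS23}. In particular, the projections $\pi_U$ to the hyperbolic spaces $\C U$ are coarsely onto. We treat $\pi_U(x)$, and $\rho^V_U$ for $V\pitchfork U$ or $V\sqsubset U$, as points. Here $\sqsubset$ denotes proper nesting. We write $c$ for a bound on the size of chains and of pairwise orthogonal sets, and $\us$ for the set of unbounded domains.

Every HHS below is an infinite finitely generated group with a word metric, and \emph{is assumed to satisfy the bounded domain dichotomy}. Our results are trivial for finite groups.

A constant is \emph{uniform} if it depends on the structures and on previously fixed constants, but not on points, domains or group elements. We write $x\approx y$ for uniformly close points, or uniformly Hausdorff-close sets. \emph{Large} means larger than a suitable uniform constant. In an implication, the constants in the conclusion may depend on those in the hypothesis. Two points \emph{agree on} $\A\subset\us$ if their projections to each member of $\A$ are uniformly close. They \emph{agree off} $\A$ if they agree on $\us\smallsetminus\A$. By the uniqueness axiom, points that agree on $\us$ are uniformly close.

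We shall use the following standard facts.
\begin{enumerate}[(H1)]
\item \emph{Realisation} \cite[Thm~3.1]{BHS19}. Suppose that any two entries of a tuple $(b_U)_{U\in\us}$ are coarsely the projections of a single point. Then the tuple is consistent, so all its entries are coarsely the projections of a single point.
\item \emph{Hierarchy paths and the distance formula} \cite[Thms~4.4, 4.5]{BHS19}. Any $x,y$ are joined by a uniform quasigeodesic whose projections are uniform unparametrised quasigeodesics. Only finitely many $d_U(x,y)$ are large.
\item \emph{Passing up} \cite[Lem.~2.5]{BHS19}. For each $K$ there is $p(K)$ such that if $d_U(x,y)$ is large for $p(K)$ domains $U$, then one of them is properly nested in some $W$ with $d_W(x,y)>K$.
\item If $U\perp U'$ then $\rho^U_V\approx\rho^{U'}_V$ whenever both are defined, by partial realisation. If $d_U(x,y)$ is large and $\rho^U_V$ is defined, then $\rho^U_V$ is close to every geodesic from $\pi_V(x)$ to $\pi_V(y)$, by consistency or bounded geodesic image.
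\item \emph{The median} \cite[\S7]{BHS19}. There is a coarse median $\mu$ of finite rank such that $\pi_U\mu(x,y,z)$ is coarsely the centre of the projected triangle, for every $U$. Hence, up to a uniform additive error,
\[d_U\big(\mu(a,b,x),\mu(a,b,y)\big)\le\min\{d_U(a,b),d_U(x,y)\}.\]
\end{enumerate}

The \emph{interval} $I(x,y)$ is the image of $\mu(x,y,\cdot)$. A map is \emph{quasimedian} if it commutes with medians up to bounded error. The median is \emph{invariant} if left multiplications are uniformly quasimedian. A \emph{rectangle} is a cyclically ordered quadruple in which $\mu(a,b,d)\approx b$ for any three consecutive terms $a,b,d$.

\begin{lemma}\label{lem:rect}
\begin{enumerate}[a)]
\item Let $x_{ij}$, for $i,j\in\{0,1\}$, be points such that $\pi_U(x_{ij})$ coarsely depends only on $i$ and $\pi_V(x_{ij})$ coarsely depends only on $j$. If $d_U(x_{00},x_{11})$ and $d_V(x_{00},x_{11})$ are large, then $U\perp V$.
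\item Opposite sides of a rectangle have coarsely the same length in each domain. If one side is long in $U$ and an adjacent side is long in $V$, then $U\perp V$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a), clearly $U\ne V$. If $U\pitchfork V$, then one of the four points violates consistency. If $U\sqsubset V$, then for some $j$ the pair $x_{0j},x_{1j}$ violates bounded geodesic image, and the case $V\sqsubset U$ is symmetric. For b), a rectangle in a tree has the form $(p,p,q,q)$ or $(p,q,q,p)$, so each projection coarsely has this form. Now apply a).
\end{proof}

\begin{theorem}[Eyries, {\cite[Thm~5.1]{PS23}}]\label{thm:eyries}
Let $H$ be a subgroup of an HHG. There is a finite $H$--invariant set of pairwise orthogonal domains with unbounded $H$--projection, the \emph{eyries} of $H$, such that every domain with unbounded $H$--projection is nested in one of them.
\end{theorem}

Finally, a cobounded action on an unbounded hyperbolic space has a loxodromic element \cite[\S3]{CCMT15}.

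\section{The canonical structure}\label{sec:canonical}

Let $(G,\s)$ be an HHS. For $\A\subset\us$, let $\A^\perp$ be the set of unbounded domains orthogonal to every member of $\A$. We call $\A^\perp$ the \emph{complement} of $\A$ and $\A^{\perp\perp}$ its \emph{closure}, and we say that $\A$ is \emph{closed} if it equals its closure. Complements are closed, as are intersections of closed sets. A closed set contains every unbounded domain nested in one of its members. Closed sets $\A,\B$ are \emph{orthogonal} if $\A\subset\B^\perp$.

The \emph{components} of a closed set are its classes under the equivalence relation generated by non-orthogonality. They are closed and pairwise orthogonal, so there are at most $c$ of them. A \emph{factor} is a closed set with exactly one component.

\begin{theorem}[Canonical structure]\label{thm:canonical}
Let $G$ be a group with an HHS structure $\s$ whose median is invariant. Then $G$ has an HHG structure $\K$ with the same median, whose domains are the nonempty closed sets, nested by inclusion. It has the following properties.
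\begin{enumerate}
\item The stabiliser of each domain acts coboundedly on its product region.
\item A domain is unbounded if and only if it is a factor.
\item A quasimedian quasiisometry between two such groups induces a relation-preserving bijection of their domains, and it descends to uniform quasiisometries of the corresponding hyperbolic spaces.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:transport} gives an action of $G$ on $\K$. Proposition~\ref{prop:finite} gives finite complexity, cofiniteness and Item~1. The hyperbolic spaces are built in Lemma~\ref{lem:hyperbolic}, and the axioms are checked in Lemma~\ref{lem:axioms}. The new projections are uniformly quasimedian, so the median is unchanged. Item~3 follows from Lemmas~\ref{lem:transport}, \ref{lem:moves} and~\ref{lem:hyperbolic}.

By Lemma~\ref{lem:hyperbolic}, the unbounded domains of $\K$ are the closures of single members of $\us$. These are factors. Conversely, let $\A$ be a factor, and apply Theorem~\ref{thm:eyries} to $H=\stab\A$ in the structure $\K$. By Item~1, the closure of each $U\in\A$ lies in an eyrie of $H$. As $\A$ has one component, it lies in a single eyrie. The group $H$ has bounded projection to every domain properly containing $\A$, so that eyrie is $\A$ itself.
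\end{proof}

It remains to prove the lemmas.

\subsection{Product regions}

\begin{lemma}\label{lem:bracket}
Let $\A$ be closed. For $V\in\us\smallsetminus(\A\cup\A^\perp)$, the points $\rho^U_V$, where $U\in\A\cup\A^\perp$ is not orthogonal to $V$, are all close to a single point $\rho^\A_V$. For any $x,y\in G$ there is a point $\br xy_\A$ that agrees with $x$ on $\A$, agrees with $y$ on $\A^\perp$, and projects close to $\rho^\A_V$ in every other $V\in\us$.
\end{lemma}

\begin{proof}
Such a $V$ fails to be orthogonal to some $A\in\A$ and to some $B\in\A^\perp$, and it is nested in neither. For every such pair, (H4) gives $\rho^A_V\approx\rho^B_V$. This proves the first claim. For the second we use (H1). Two coordinates in $\A$ are realised by $x$, and two in $\A^\perp$ by $y$. Any other two are realised by applying partial realisation to a suitable pair $A\in\A$, $B\in\A^\perp$.
\end{proof}

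By uniqueness, this \emph{bracket} is uniformly coarsely Lipschitz. Its image $P_\A$ is the \emph{product region} of $\A$. The sets $F_\A(y)=\br Gy_\A$ are the \emph{fibres} of $\A$. Comparing coordinates gives the following.
\begin{enumerate}[(P1)]
\item If $\A_1,\dots,\A_k$ are pairwise orthogonal, then the iterated bracket $\br{x_1}{\cdots\br{x_k}{y}_{\A_k}\cdots}_{\A_1}$ agrees with $x_i$ on $\A_i$ and lies close to $P_{\A_i}$, for every $i$.
\item If $p\in P_\B$, then $\br pp_\A$ is close to the product region of $(\A\cup\B)^{\perp\perp}$. If $\B\subset\A$, then it is also close to $P_\B$.
\item If $\W$ is a component of $\A$, then $P_\A$ lies in a uniform neighbourhood of $P_\W$.
\item If $\A$ is the closure of a set of domains in which $x$ and $y$ are far apart, then $d(x,P_\A)$ is bounded in terms of $\sup_{V\notin\A}d_V(x,y)$.
\end{enumerate}
For (P4), note that each $V\notin\A\cup\A^\perp$ fails to be orthogonal to one of the given domains, and apply (H4).

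\begin{lemma}[Transporting closed sets]\label{lem:transport}
Let $g$ be a quasimedian quasiisometry of HHSs. There is a unique bijection $\A\mapsto g\A$ of closed sets such that $x,y$ agree on $\A$ if and only if $gx,gy$ agree on $g\A$. It preserves inclusions, complements and components, and $g\br xy_\A\approx\br{gx}{gy}_{g\A}$. If $x,y$ agree off $\A$, then $gx,gy$ agree off $g\A$. All constants depend only on those of $g$.
\end{lemma}

\begin{proof}
Let $\B=\A^\perp$. Let $\A'$ be the set of domains in which the image of some fibre of $\A$ has large diameter, and define $\B'$ likewise. The points $\br xy_\A,\br{x'}y_\A,\br{x'}{y'}_\A,\br x{y'}_\A$ form a rectangle, and so do their images. By Lemma~\ref{lem:rect}, the set $\A'$ is contained in $\A_1=(\B')^\perp$. Thus the points in the image of a fibre of $\A$ agree off $\A_1$, and those in the image of a fibre of $\B$ agree off $\A_1^\perp$. Every $V\notin\A_1\cup\A_1^\perp$ therefore has $\pi_V(gP_\A)$ bounded. Such a $V$ fails to be orthogonal to some member of $\B'$, so (H4) shows that $gP_\A$ lies close to $P_{\A_1}$.

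Repeat this for $\A_1$ and a quasiinverse of $g$, obtaining a closed set $\A_2$. Points in a fibre of $\A$ agree off $\A_2$, and points in a fibre of $\B$ agree off $\A_2^\perp$. Hence $\A\subset\A_2$ and $\A^\perp\subset\A_2^\perp$, which forces $\A_2=\A$. Setting $g\A=\A_1$, we obtain $gP_\A\approx P_{g\A}$, and $g$ respects both families of fibres.

The point $\br xx_\A$ is coarsely the unique $p\in P_\A$ with $\mu(x,p,q)\approx p$ for all $q\in P_\A$, so it is respected by $g$. So is $\br xy_\A$, because it shares a fibre of $\B$ with $\br xx_\A$ and a fibre of $\A$ with $\br yy_\A$.

The remaining notions can be expressed with brackets and medians. Two points $x,y$ agree on $\A$ exactly when $\br xx_\A\approx\br yx_\A$. By (H5), they agree off $\A$ exactly when $x\approx\mu(x,y,\br xx_\A)$ and $y\approx\mu(x,y,\br yx_\A)$. A closed set $\mathcal D$ lies in $\A$ exactly when $x$ agrees with $\br xy_\A$ on $\mathcal D$ for all $x,y$. Similarly, it lies in $\A\cup\A^\perp$ exactly when $x$ always agrees with $\br xx_\A$ on $\mathcal D$. These descriptions give the other claims, including uniqueness.
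\end{proof}

\subsection{Finiteness}

For the rest of the section the median of $G$ is invariant. By Lemma~\ref{lem:transport}, the group $G$ acts on the closed sets, although it need not act on $\s$. Call a closed set $\A$ \emph{homogeneous} if there is a constant, possibly depending on $\A$, up to which every point of $G$ agrees on $\A$ with some element of $\stab\A$.

\begin{lemma}\label{lem:homog}
If $\B$ is the complement of a finite set, then $F_\B(1)$ lies in a finite neighbourhood of $\stab\B$. In particular, $\B$ and its components are homogeneous.
\end{lemma}

\begin{proof}
Write $\B=\mathcal F^\perp$ with $\mathcal F$ finite, and let $\A=\B^\perp$. Choose a finite set $Q\ni1$ with large diameter in each member of $\mathcal F$. The tuples $Q_y=(\br qy_\A)_{q\in Q}$ have diameter bounded independently of $y$, so they fall into finitely many $G$--orbits. Suppose that $gQ_y=Q_{y'}$. The entries of $Q_{y'}$ then agree off $g\A$, so $\mathcal F\subset g\A$, and hence $\A\subset g\A$. By symmetry $g$ fixes $\A$. Thus the points $\br1y_\A\approx\br y1_\B$ lie in finitely many orbits of $\stab\B$. For the last claim, a finite index subgroup of $\stab\B$ fixes each component.
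\end{proof}

The \emph{level} of $U\in\s$ is the length of the longest chain with top $U$. For a nonempty closed set $\A$, let $\lambda(\A)$ be the largest $\lambda$ with the following property.
\begin{quote}
For every $K$ there is a finite set $Q\subset G$ such that, for all $g\in G$, some $U\in g\A$ of level at least $\lambda$ has $\diam\pi_U(gQ)>K$.
\end{quote}
Lemma~\ref{lem:transport} gives $1\le\lambda(\A)\le c$. As in the proof of Theorem~\ref{thm:eyries}, we shall produce many domains and pass up.

\begin{lemma}\label{lem:levels}
If $\A$ is a homogeneous factor and $\B\subsetneq\A$ is closed and nonempty, then $\lambda(\B)<\lambda(\A)$.
\end{lemma}

\begin{proof}
Let $H=\stab\A$, and call a domain \emph{high} if its level is at least $\lambda(\B)$.

\smallskip
\underline{Step 1:} \emph{For all $K,N$ there is a finite set $Q'\subset H$ such that, for each $g$, at least $N$ high domains $U\in g\A$ have $\diam\pi_U(gQ')>K$.}

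By homogeneity and Lemma~\ref{lem:transport}, it suffices to find $Q'$ in $G$. We may assume that $K$ is large. Let $Q$ be as in the definition of $\lambda(\B)$, and let $\mathcal R$ be the finite set of members of $\B$ in which the diameter of $Q$ exceeds the threshold of (H2). Suppose that $U\in g\B$ has $\diam\pi_U(gQ)>K$. By (P4) and Lemma~\ref{lem:transport}, the closed set $\U=g^{-1}(\{U\}^{\perp\perp})$ satisfies
\begin{equation}\label{eq:visible}
\U\subset\B,\qquad \U\cap\mathcal R\ne\varnothing,\qquad d(1,P_\U)\le r,
\end{equation}
where $r$ depends only on $Q$. For any closed set $\U$, let $Y(\U)$ be the set of $h\in H$ for which $h^{-1}\U$ satisfies \eqref{eq:visible}. Note that $Y(h\U)=hY(\U)$ for $h\in H$.

We claim that for each finite $T\subset H$ there is a finite $T'\subset H$ such that every $Y(\U)$ misses $hT$ for some $h\in T'$. If $Y(\U)$ misses $T$, take $h=1$. Otherwise, after translating by an element of $T$, we may assume that $\U$ satisfies \eqref{eq:visible}. As $\A$ is a factor, we can fix for each member of $\mathcal R$ a sequence in $\A$ leading from it to $\A\smallsetminus\B$, with consecutive terms non-orthogonal. One of these sequences starts in $\U$. Its first term $V$ outside $\U$ is also outside $\U^\perp$, so $\pi_V(Y(\U))$ lies within a distance of $\pi_V(1)$ that depends only on $r$. Any $h\in H$ with $d_V(1,h)$ big enough will therefore do, and such an $h$ exists by homogeneity. There are finitely many possibilities for $V$, which proves the claim.

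Put $T_1=\{1\}$ and $T_{N+1}=T_N'T_N$. By induction, $T_N$ cannot be covered by fewer than $N$ sets $Y(\U)$. Given $g$ and $h\in T_N$, choose a high $U\in gh\B$ with $\diam\pi_U(ghQ)>K$. Then $h\in Y(g^{-1}(\{U\}^{\perp\perp}))$. At least $N$ domains therefore occur as $h$ varies, and we can take $Q'=T_NQ$.

\smallskip
\underline{Step 2:} \emph{For all $K,N$ there is a finite set $S\subset H$ such that, for each $g$, there is $h\in S$ with $d_U(g,gh)>K$ for at least $N$ high domains $U\in g\A$.}

We use induction on $N$, the case $N=0$ being trivial. Take $Q'$ from Step~1 for $2K$ and $N+1$. Choose $K'$ so that $K'-K$ exceeds the distance by which right multiplication by $Q'$ can move any projection, and take $S$ for $K'$ and $N$. Given $g$, we obtain $h\in S$ and domains $U_1,\dots,U_N$. Step~1, applied to $gh$, gives a further high domain $U\in g\A$ and an element $q\in Q'$ with $d_U(g,ghq)>K$. We still have $d_{U_i}(g,ghq)>K$ for all $i$, so $SQ'$ is as required.

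\smallskip
\underline{Step 3:} Take $N=p(K)$. Passing up gives a domain $W$ with $d_W(g,gh)>K$ in which a high member of $g\A$ is properly nested. The set $gH$ lies within a distance of $P_{g\A}$ that is independent of $g$ and $K$. For large $K$ we therefore have $W\in g\A\cup g\A^\perp$, and so $W\in g\A$. Hence $\lambda(\A)>\lambda(\B)$.
\end{proof}

\begin{prop}\label{prop:finite}
Chains of closed sets have bounded length, each $\stab\A$ is at finite Hausdorff distance from $P_\A$, and there are finitely many $G$--orbits of closed sets.
\end{prop}

\begin{proof}
Give the complement of a finite set the weight $\sum(c+1)^{\lambda(\W)}$, summed over its components $\W$. Weights are bounded, and by Lemmas~\ref{lem:homog} and~\ref{lem:levels} they strictly increase under proper inclusion. Chains of such complements therefore have bounded length. Every closed set is a directed intersection of such complements, so it is one of them.

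Let $H=\stab\A$. It lies in a finite neighbourhood of $P_\A$. By Lemma~\ref{lem:homog}, both $F_\A(1)$ and $F_{\A^\perp}(1)$ lie in a finite neighbourhood of $H$. Given $p\in P_\A$, choose $h\in H$ near $\br p1_\A$. Then $h^{-1}p$ is near $F_{\A^\perp}(1)$, so $p$ is near $H$.

Suppose that there are infinitely many orbits. Let $\B$, possibly empty, be a maximal closed set that is properly contained in closed sets $\A_1,\A_2,\dots$ from distinct orbits. By (P2) there is a point $o_n$ close to both $P_\B$ and $P_{\A_n}$. For any $x$, the points $y_n=\br x{o_n}_{\A_n}$ and $z_n=\br x{o_n}_\B$ agree on $\B$ and off $\A_n$. Their distance is a coarsely Lipschitz function of $x$, which is small at $o_n$ and is unbounded. We can thus arrange that it is approximately $D$, for a fixed large $D$.

After translating $\A_n$ by $\stab\B$ and passing to a subsequence, the pair $(y_n,z_n)$ is independent of $n$. By uniqueness, its two points are far apart in some domain $V$. Then $V\in\A_n\smallsetminus\B$ for all $n$, so the closure of $\B\cup\{V\}$ contradicts the maximality of $\B$.
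\end{proof}

\subsection{The hyperbolic spaces}

Let $\Top\A$ be the set of $U\in\us$ whose closure is $\A$. A closed set meets $\Top\A$ only if it contains $\A$, and no two members of $\Top\A$ are orthogonal. Put $\delta_\A=\sup_{U\in\Top\A}d_U$, which is zero if $\Top\A$ is empty.

\begin{lemma}\label{lem:moves}
Let $\A$ be closed and nonempty. Suppose that $x,y$ agree off $\A$ and that $\delta_\A(x,y)$ is bounded. Then they are joined by a sequence of boundedly many points near $I(x,y)$, in which any two consecutive points agree off some closed proper subset of $\A$.

Consequently, if $g$ is a quasimedian quasiisometry, then $\delta_{g\A}(gx,gy)$ is bounded in terms of $\delta_\A(x,y)$, for all $x,y$.
\end{lemma}

\begin{proof}
For large $s$, the domains with $d_V(x,y)>s$ lie in $\A\smallsetminus\Top\A$. By passing up, fewer than $p(s)$ of them are maximal. The closures $\B_1,\dots,\B_m$ of the maximal ones are proper subsets of $\A$, and $x,y$ agree off $\bigcup\B_i$. Let
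\[x'=\mu(x,y,\br xx_{\B_1}),\qquad y'=\mu(x,y,\br yx_{\B_1}).\]
By (H5), $x'$ and $y'$ agree off $\B_1$. The pairs $x,x'$ and $y',y$ agree off $\B_2\cup\dots\cup\B_m$, so we can use induction on $m$.

For the consequence, first replace $x,y$ by $\br x1_\A,\br y1_\A$. Then apply Lemma~\ref{lem:transport} to each step of the sequence.
\end{proof}

Fix a large $K$. Let $\C\A$ be the graph with vertex set $G$ in which $x,y$ are adjacent if $\delta_{g\A}(gx,gy)\le K$ for some $g\in G$. Write $d_\A$ for its metric, and let $\pi_\A$ be the identity on vertices. Left multiplication by $g$ is an isometry $\C\A\to\C(g\A)$.

\begin{lemma}\label{lem:hyperbolic}
Each of $d_\A$ and $\delta_\A$ is uniformly bounded in terms of the other. The graph $\C\A$ is uniformly hyperbolic, and $I(x,y)$ is uniformly Hausdorff-close in $\C\A$ to any geodesic from $x$ to $y$. In particular, $\pi_\A$ is uniformly quasimedian.
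\end{lemma}

\begin{proof}
By Lemma~\ref{lem:moves}, $\delta_\A$ is bounded on edges, so it is bounded in terms of $d_\A$. Conversely, suppose that $\delta_\A(x,y)\le r$. We may assume that $x,y\in F_\A(1)$. Cut a hierarchy path from $x$ to $y$ each time its $\delta_\A$--distance from the previous cut exceeds $K/2$. This gives an edge path. Each piece but the last makes progress $K/2$ in some $U\in\Top\A$, and $d_U(x,y)$ is then large. The number of pieces using a given $U$ is bounded in terms of $r$. So is the number of domains used. Otherwise, passing up would give a domain $W$ above one of them with $d_W(x,y)$ much larger than $r$. This $W$ would lie in $\A$, and hence in $\Top\A$, a contradiction.

For hyperbolicity we use \cite[Prop.~3.1]{Bow14}. This says that if pairs of vertices of a graph are joined by connected subgraphs that form uniformly slim triangles and are uniformly bounded for adjacent pairs, then the graph is uniformly hyperbolic and the subgraphs are uniformly Hausdorff-close to geodesics.

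The intervals span connected subgraphs, and these are bounded for adjacent pairs by (H5). Let $z\in I(x,y)$ and $w\in G$. The points $z,\ \mu(x,w,z),\ \mu(x,y,w),\ \mu(y,w,z)$ form a rectangle, as can be checked in a tree. Since $\Top\A$ contains no orthogonal pair, Lemma~\ref{lem:rect} shows that $z$ is $\delta_\A$--close to $\mu(x,w,z)$ or to $\mu(y,w,z)$. So triangles are slim.
\end{proof}

If $\B\subsetneq\A$, or if $\B$ and $\A$ are transverse (neither comparable nor orthogonal), then $\Top\A$ is disjoint from $\B\cup\B^\perp$. The set $\rho^\B_\A=\bigcup_gg^{-1}P_{g\B}\approx P_\B$ is then uniformly bounded in $\C\A$, and it is equivariant. For $\B\subsetneq\A$, let the downward map $\C\A\to\C\B$ be the identity on vertices.

\begin{lemma}\label{lem:axioms}
These data satisfy the axioms of an HHS, and $P_\A$ is coarsely the standard product region of $\A$.
\end{lemma}

\begin{proof}
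The projections are Lipschitz and coarsely onto. Complexity is finite by Proposition~\ref{prop:finite}, and $\A\cap\B^\perp$ is a container for $\B$ in $\A$. Uniqueness, and the statement about $P_\A$, hold because the sets $\Top\B$ partition $\us$. Partial realisation is (P1).

\emph{Consistency.} Let $\A,\B$ be transverse. Any $U\in\Top\A$ and $V\in\Top\B$ are transverse, with $\rho^V_U\approx\pi_U(P_\B)$ and $\rho^U_V\approx\pi_V(P_\A)$. Consistency in $\s$ shows that no point is both $\delta_\A$--far from $P_\B$ and $\delta_\B$--far from $P_\A$. Consistency for nested domains is trivial. If $\B\subset\B'$, then $P_\B$ and $P_{\B'}$ come close by (P2), which gives the condition relating $\rho^\B_\A$ and $\rho^{\B'}_\A$.

\emph{Bounded geodesic image.} Let $\B\subsetneq\A$, and suppose that $d_V(x,y)$ is large for some $V\in\Top\B$. Take $p\in P_\B$. For every $U\in\Top\A$, the point $\rho^V_U$ is defined and is close to $\pi_U(p)$. By (H4), $p$ agrees with $\mu(x,y,p)$ on $\Top\A$. Thus geodesics of $\C\A$ from $x$ to $y$ pass close to $\rho^\B_\A$.

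\emph{Large links.} Let $x_0,\dots,x_n$ be a geodesic of $\C\A$. Replacing each $x_i$ by $\br{x_i}1_\A$ changes the projections to subsets of $\A$ by a bounded amount, so we do this. As in Lemma~\ref{lem:moves}, for a fixed large $s$ and each $i$, boundedly many of the domains with $d_V(x_i,x_{i+1})>s$ are maximal. Their closures are proper subsets of $\A$, and their $\rho$--points are close to $x_i$. This gives a list of closed sets whose length is linear in $n$.

Now let $\B\subsetneq\A$ have $d_\B(x_0,x_n)$ very large. By bounded geodesic image, all but a bounded part of this distance is covered by boundedly many consecutive steps. Hence $\delta_\B(x_i,x_{i+1})>s$ for some $i$, and $\B$ lies in a member of the list.
\end{proof}

We finish by describing the factors. A factor $\W$ is a \emph{line} if $\C\W$ is a quasiline, and is \emph{bushy} otherwise. An \emph{axis} in $\W$ is a coarsely Lipschitz map $\R\to G$ whose points agree off $\W$ and whose projection to $\C\W$ is a parametrised quasigeodesic. A \emph{tripod} consists of three rays with a common origin, any two of which form an axis.

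\begin{lemma}\label{lem:axes}
Let $\W$ be a factor.
\begin{enumerate}[a)]
\item Every point of $P_\W$ lies on a uniform axis. If $\W$ is bushy, it is the origin of a uniform tripod.
\item If $\B\subsetneq\W$, then $\pi_\B$ is coarsely constant on each axis, with value coarsely determined by either endpoint in $\partial\C\W$.
\item A line has no nonempty closed proper subset, and its fibres are uniform quasilines.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\stab\W$ acts coboundedly on $\C\W$, so it contains a loxodromic $h$, whose powers give an axis in $F_\W(1)$. If $\W$ is bushy, then the endpoints of $h$ are not an invariant pair, so a conjugate of $h$ supplies a third ray. Translating, and using Proposition~\ref{prop:finite}, proves a).

An axis spends bounded time near $\rho^\B_\W$, so b) follows from bounded geodesic image. If $\W$ is a line, then a) and b) show that $\C\B$ is bounded for all $\B\subsetneq\W$. Thus $\W=\Top\W$, and the fibres are quasiisometric to $\C\W$.
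\end{proof}

\section{Proof of the main theorem}\label{sec:main}

A nonempty family $\bW=\{\W_1,\dots,\W_k\}$ of pairwise orthogonal factors is \emph{saturated} if each member is the complement of the union of the others. Then no unbounded domain is orthogonal to every member. Let $P_\bW$ be the image of the iterated bracket from (P1), with $y=1$. It is uniformly coarsely connected, and it is coarsely the product of the fibres of the $\W_i$.

\begin{lemma}\label{lem:saturated}
\begin{enumerate}[a)]
\item If $\A$ is closed, then the components of $\A$ and of $\A^\perp$ form a saturated family $\bW$, and $P_\bW\approx P_\A$.
\item Let $\bW$ be saturated, and let $\bV$ be a family of pairwise orthogonal factors of the same size. If each member of $\bW$ lies in a member of $\bV$, then $\bV=\bW$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) is immediate from the definitions. In b), no member of $\bV$ is orthogonal to all of $\bW$, so each contains exactly one $\W_i$. It is orthogonal to the others, so it equals $\W_i$.
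\end{proof}

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $f:G\to G'$ be a quasiisometry between HHGs.
\begin{enumerate}
\item There is a bijection $\W\mapsto\W'$ between bushy factors, preserving inclusion and orthogonality, with $f(P_\W)\approx P_{\W'}$.
\item There are uniform quasiisometries $f_\W:\C\W\to\C\W'$ with $\pi_{\W'}f(x)\approx f_\W\pi_\W(x)$ for all $x\in G$.
\item There is a size-preserving bijection $\bW\mapsto\bW'$ between saturated families with $f(P_\bW)\approx P_{\bW'}$.
\end{enumerate}
All constants depend only on the two structures and on the quasiisometry constants of $f$.
\end{theorem}

We deduce this from the following statement, which is proved in Section~\ref{sec:cones}.

\begin{prop}\label{prop:regions}
There are bijections $\bW\mapsto\bW'$ of saturated families and $\W\mapsto\W'$ of bushy factors, inverse to those for a quasiinverse of $f$, with the following properties.
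\begin{enumerate}[a)]
\item $|\bW'|=|\bW|$ and $f(P_\bW)\approx P_{\bW'}$.
\item The bushy members of $\bW'$ are the images of those of $\bW$.
\item Two points of $P_\bW$ agree on a bushy $\W\in\bW$ if and only if their images agree on $\W'$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Item~3 is part of the proposition. By Lemma~\ref{lem:saturated}, $f(P_\W)$ lies near $P_{\W'}$, and symmetry gives $f(P_\W)\approx P_{\W'}$. By c), $f$ carries fibres of $\W^\perp$ to fibres of $\W'^\perp$. If $\V\subset\W$ are bushy, then by (P2) some fibre of $\W^\perp$ lies near a fibre of $\V^\perp$. The same holds for the images, so $\W'^\perp\subset\V'^\perp$ and $\V'\subset\W'$. Thus inclusions are preserved in both directions. We prove Item~2 in three steps.

\smallskip
\underline{Step 1:} \emph{If $x,y$ agree off a closed set $\A$, and $\U\not\subset\A$ is bushy, then $d_{\U'}(fx,fy)$ is bounded.}

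By (P4), we can shrink $\A$ so that $x,y$ are close to a common fibre. Apply Proposition~\ref{prop:regions} to the family from Lemma~\ref{lem:saturated}a). It shows that $fx,fy$ agree off a union of lines and of factors $\V'$, where $\V$ is a bushy component of $\A$. None of these contains $\U'$, so none meets $\Top\U'$.

\smallskip
\underline{Step 2:} \emph{The restriction of $f$ to $P_\W$ descends to a uniform quasiisometry $f_\W:\C\W\to\C\W'$.}

Let $x,y\in P_\W$ have $d_\W(x,y)$ bounded. By c), we may replace $y$ by $\br yx_\W$. Lemma~\ref{lem:moves} and Step~1 then bound $d_{\W'}(fx,fy)$. Every vertex $x$ of $\C\W$ is adjacent to $\br xx_\W\in P_\W$, so we obtain a coarsely Lipschitz map $f_\W$. A quasiinverse of $f$ gives a coarse inverse.

\smallskip
\underline{Step 3:} \emph{If $\U$ is bushy and $d_\U(x,y)$ is bounded, then so is $d_{\U'}(fx,fy)$.}

We prove this for pairs that agree off a closed set $\A$, by induction on the length of the longest chain of closed sets below $\A$. By Step~1 we may assume that $\U\subset\A$. By (P4) and induction we may assume that $x,y$ are close to a fibre of $\A$. If $d_\A(x,y)$ is bounded, then we conclude by Lemma~\ref{lem:moves} and induction, because $I(x,y)$ is bounded in $\C\U$. This covers the cases where $\A=\U$ and where $\A$ is not a factor.

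Otherwise $\A=\W$ is a bushy factor, and $\U'\subsetneq\W'$. A hierarchy path from $x$ to $y$ stays near $P_\W$. By Step~2, its image projects to an unparametrised quasigeodesic of $\C\W'$. If this stays far from $\rho^{\U'}_{\W'}$, then bounded geodesic image finishes the proof. If not, let $x_1,y_1$ be the first and last points of the path whose images project within a fixed large distance of $\rho^{\U'}_{\W'}$. Bounded geodesic image bounds $d_{\U'}(fx,fx_1)$ and $d_{\U'}(fy_1,fy)$. Both $d_\W(x_1,y_1)$ and $d_\U(x_1,y_1)$ are bounded, so the previous case applies to $x_1,y_1$.

\smallskip
Applying Step~3 to $x$ and $\br xx_\W$ proves Item~2. Finally, if $\V$ and $\W$ are orthogonal and bushy, then $G\to\C\V\times\C\W$ is coarsely onto. By Item~2 so is $G'\to\C\V'\times\C\W'$, and Lemma~\ref{lem:rect}a) shows that $\V'$ and $\W'$ are orthogonal.
\end{proof}

\section{Consequences}\label{sec:consequences}

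\begin{coro}\label{cor:invariance}
Let $(G,\s)$ be an HHG in which no domain is a quasiline or, more generally, no factor is a line. Every quasiisometry from $G$ to an HHG is quasimedian, so all HHG structures on $G$ have the same median. Every finitely generated group quasiisometric to $G$ is an HHG.
\end{coro}

\begin{proof}
We first check that a line $\W$ gives a quasiline domain of $\s$. Apply Theorem~\ref{thm:eyries} to $H=\stab\W$ in the structure $\s$. All members of $\W$ are nested in a single eyrie $W$, which is fixed by $H$. It lies in $\W$, because $H$ is at finite distance from $P_\W$. The action of $H$ on $\C W$ is cobounded, so it has a loxodromic $h$. The projection $\pi_W$ factors through a coarsely Lipschitz map $\C\W\to\C W$. Hence $h$ is loxodromic on the quasiline $\C\W$, and its orbits are coarsely dense in both spaces. So $\C W$ is a quasiline.

Now suppose that $G$ has no lines, and let $f:G\to G'$ be a quasiisometry of HHGs. Every factor belongs to a saturated family, so $G'$ has no lines by Proposition~\ref{prop:regions}. Quasiisometries of hyperbolic spaces are quasimedian. By Theorem~\ref{thm:rigid}, the points $f\mu(x,y,z)$ and $\mu(fx,fy,fz)$ therefore have close projections to every factor. By uniqueness, $f$ is quasimedian, with constant depending only on its quasiisometry constants.

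If $\Gamma$ is quasiisometric to $G$, pull $\s$ back to an HHS structure on $\Gamma$ \cite[Prop.~1.10]{BHS19}. Left multiplications of $\Gamma$ correspond to uniform quasiisometries of $G$, so the median of $\Gamma$ is invariant. Theorem~\ref{thm:canonical} shows that $\Gamma$ is an HHG.
\end{proof}

Theorem~\ref{thm:canonical} also determines which finite extensions of HHGs are HHGs. For crystallographic groups, this question was settled in \cite{PS23}.

\begin{coro}
Let $G$ be a finite index normal subgroup of $\Gamma$. Then $\Gamma$ is an HHG if and only if $G$ has an HHG structure for which conjugation by each element of $\Gamma$ is quasimedian.
\end{coro}

\begin{proof}
Conjugation by $\gamma$ is at bounded distance from left multiplication by $\gamma$. If $\Gamma$ is an HHG, restrict its structure to $G$. Conversely, transfer the structure of $G$ to $\Gamma$. The median is preserved by $G$ and by a finite transversal, so it is invariant, and Theorem~\ref{thm:canonical} applies.
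\end{proof}

A \emph{maximal product region} is a set $P_\A$, with $\A$ and $\A^\perp$ nonempty, that is maximal among such sets under coarse inclusion. By Theorem~\ref{thm:eyries}, the components of $\us$ correspond to the eyries of $G$. Thus $G$ is quasiisometric to $\R^e\times F_1\times\dots\times F_b$, where $e$ components are lines and the $F_i$ are fibres of the bushy ones.

\begin{coro}\label{cor:products}
A quasiisometry of HHGs sends each maximal product region to within finite Hausdorff distance of a maximal product region. It preserves $e$ and $b$ and, after reordering, it descends to a quasiisometry of each $F_i$.
\end{coro}

\begin{proof}
If $\A$ and $\A^\perp$ are nonempty, then $f(P_\A)\approx P_{\bW'}$ with $|\bW'|\ge2$. This lies near $P_\V$ for any $\V\in\bW'$, and $\V^\perp$ is nonempty. The same holds for a quasiinverse, so maximality gives the first claim. For the second, apply Proposition~\ref{prop:regions} to the family $\bW$ of components of $\us$. Since $P_{\bW'}\approx G'$, the family $\bW'$ is the corresponding one for $G'$.
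\end{proof}

\section{Asymptotic cones}\label{sec:cones}

Our goal in this section is to prove Proposition~\ref{prop:regions}. We first establish a version of it at a single point of an asymptotic cone, Proposition~\ref{prop:local}, and then return to the group.

Let $Z$ be an asymptotic cone of an HHG, with respect to an ultrafilter $\omega$. The median converges to a Lipschitz operation that makes $Z$ a median algebra of finite rank \cite{Bow13}. Moreover, $Z$ is bilipschitz to a CAT(0) space, by \cite[\S6]{Bow18} and \cite[Thm~1.1]{Bow16}. Any two points are joined by a limit of hierarchy paths. This is a \emph{monotone} arc: each of its subarcs lies in the interval between its endpoints.

When working in $Z$, a closed set means an $\omega$--class of sequences of closed sets, and likewise for factors and families. As chains and orthogonal families have bounded size, these have complements, intersections and components as before, and Lemma~\ref{lem:saturated}b) holds for them. We keep the notation $P_\A$ for the ultralimit of the product regions, and we put $\K_z=\{\A:z\in P_\A\}$. For $\A\in\K_z$ the brackets converge, and they partition $P_\A$ into closed convex fibres.

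\subsection{Supports}

Say that $x,y\in Z$ \emph{differ within} $\A=(\A_n)$ if they have representatives $x_n,y_n$ that agree off $\A_n$, with a constant independent of $n$.

\begin{lemma}\label{lem:support}
\begin{enumerate}[a)]
\item There is a smallest closed set $\supp(x,y)$ within which $x,y$ differ. It is nonempty if $x\ne y$. It can only decrease on passing to a subinterval, and it is the same for opposite sides of a rectangle.
\item Adjacent sides of a rectangle have orthogonal supports.
\item $\K_z$ is closed under complements, intersections and components. If $\A=\supp(z,x)$, then $\A\in\K_z$ and $x\in F_\A(z)$. Any two points of $F_\A(z)$ differ within $\A$.
\item If $\A_1,\dots,\A_k\in\K_z$ are pairwise orthogonal, then their fibres through $z$ span a convex subset isomorphic to $\prod F_{\A_i}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a,b$ differ within $\A$ and $x,y$ differ within $\B$, then by (H5) the points $\mu(a,b,x)$ and $\mu(a,b,y)$ differ within $\A\cap\B$. Together with uniqueness and the bound on chains, this proves a).

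Let $(a,b,c,d)$ be a rectangle in $Z$, and choose representatives with $b_n,d_n\in I(a_n,c_n)$. Replacing $a_n$ and $c_n$ by $\mu(a_n,b_n,d_n)$ and $\mu(c_n,b_n,d_n)$ gives representatives that form uniform rectangles. Orthogonal sets have orthogonal closures, so b) follows from Lemma~\ref{lem:rect}.

The first claim of c) follows from (P2) and (P3). If $\A=\supp(z,x)$ is witnessed by $z_n,x_n$, then by minimality $\A_n$ is $\omega$--almost surely the closure of the set of domains in which they are far apart. So (P4) applies. The last claim of c) is clear, and d) follows from (P1).
\end{proof}

A \emph{segment} is an interval that is a topological arc. Its support is that of its endpoints. By c) and d), an interval splits as a product over the components of its support, so the support of a segment is a factor. A segment is \emph{straight} if all its subsegments have the same support.

A \emph{direction} at $z$ is a germ of segments issuing from $z$. Its support is that of any sufficiently short representative, and it is straight if it has a straight representative. Directions are \emph{orthogonal} if their supports are.

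\begin{lemma}\label{lem:directions}
Let $\W\in\K_z$ be a factor. A limit of uniform axes in $\W$ is a convex copy of $\R$ whose subsegments all have support $\W$. If $\W$ is bushy, then it supports at least three straight directions at $z$. If $\W$ is a line, then it supports exactly two directions at $z$, and both are straight.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:axes}b), the points of an axis agree off $\Top\W_n$. By uniqueness, intervals between them stay near the axis, so the limit is convex. Suppose that two distinct points of the limit differ within some $\B\subsetneq\W$. By (H5), we can project the witnesses into a neighbourhood of the axis. They are then close in $\C\W_n$ but far apart on the axis, which is absurd. The remaining claims follow from Lemma~\ref{lem:axes}.
\end{proof}

A \emph{cube} is a convex subset of $Z$ that is a product of segments. It is \emph{essential} if, for each subcube of the same dimension, no nonempty closed set is orthogonal to the supports of all its edges.

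Pairwise orthogonal directions at $z$ span a germ of a cube, which we call an \emph{orthant}. An orthant is essential if it has an essential representative. Convex subsets of cubes are boxes, so two orthants meet in the orthant spanned by their common directions. For the same reason, a direction contained in a finite union of orthants is one of their spanning directions.

A \emph{$k$--flat at $z$} is the union of the $2^k$ orthants determined by $k$ pairs of directions, where directions from different pairs are orthogonal. It is the germ of a $k$--disc. It is \emph{balanced} if the two directions in each pair have the same support. A union of orthants is called essential if its orthants are, and straight if its directions are.

Two observations will be used repeatedly.
\begin{enumerate}[(E1)]
\item Suppose that an orthant is obtained from an essential one by replacing some directions with straight ones. If the closure of the new supports contains the old supports, then the new orthant is essential.
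\item Every straight orthant extends to a straight essential one. Indeed, add a straight direction for each component of the complement of its supports.
\end{enumerate}

\subsection{Recognising essential flats}

Homology is reduced, with coefficients in $\Z/2$. Call an interior point $y$ of a topological $k$--disc $\Delta\subset Z$ \emph{unavoidable} if $H_k(\Delta,\Delta\smallsetminus y)\to H_k(Z,Z\smallsetminus y)$ is injective. By excision, this depends only on the germ of $\Delta$ at $y$. As $Z$ is contractible, it means that $\partial\Delta$ does not bound in $Z\smallsetminus y$. In particular, the unavoidable points form a closed subset of the interior of $\Delta$.

We recall an approximation procedure of Bowditch \cite[\S\S3--4]{Bow18}. A finite subset of $Z$ generates a finite subalgebra $\Pi$, which is the vertex set of a finite CAT(0) cube complex $\Upsilon$. For each hyperplane, choose a monotone arc joining the ends of one dual edge, and transfer it to the parallel edges using the median. Products of these arcs embed $\Upsilon$ in $Z$.

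Any map from a finite $k$--dimensional simplicial complex to $Z$ can be uniformly approximated by a map into the $k$--skeleton of such an $\Upsilon$. Indeed, subdivide finely, let $\Pi$ contain the images of the vertices, and extend over skeleta, keeping each simplex in the convex hull in $\Upsilon$ of its vertices. These hulls are contractible, and they are small because the median is Lipschitz. The approximation is homotopic to the original map by a small homotopy.

\begin{lemma}\label{lem:discs}
\begin{enumerate}[a)]
\item Every interior point of an essential cube is unavoidable.
\item If every interior point of a $k$--disc is unavoidable, then its germ at each interior point is a finite union of essential $k$--orthants.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $C$ be an essential $k$--cube, and suppose that $\partial C$ bounds a chain missing an interior point $y$. Approximate the chain, including the corners of $C$ in $\Pi$. Then $C$ is a convex subcomplex of $\Upsilon$, subdivided into subcubes, and the approximation of $\partial C$ stays in $C$. Hence $\partial C$ bounds in $\Upsilon$ outside a neighbourhood of $y$.

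Choose a point $y_1$ of that neighbourhood in an open $k$--cell of $C$. This cell is not a face of a $(k+1)$--cell, by Lemma~\ref{lem:support}b) and essentiality. So $C$ represents a nonzero class of $H_k(\Upsilon,\Upsilon\smallsetminus y_1)\cong H_{k-1}(\Upsilon\smallsetminus y_1)$, a contradiction.

b) Let $y$ be an interior point of the disc $\Delta$. Approximate $\Delta$, with $y\in\Pi$. The boundary $\partial\Delta$ is filled by the approximation together with a small homotopy. By unavoidability, a neighbourhood of $y$ in $\Delta$ lies in the $k$--skeleton of $\Upsilon$. By invariance of domain, near $y$ the disc meets each open $k$--cell in an open and closed set, and its intersection with the $(k-1)$--skeleton is nowhere dense in $\Delta$. The germ of $\Delta$ at $y$ is thus a finite union of corners of $k$--cells.

Let $Q=\gamma_1\times\dots\times\gamma_k\subset\Delta$ be such a corner, where $\gamma_i$ is a monotone arc from $y$ to $a_i$. It lies in the product $\prod I(y,a_i)$. Suppose that $\gamma_1\ne I(y,a_1)$. Then another monotone arc $\gamma$ joins $y$ to $a_1$, and it misses some interior point $p$ of $\gamma_1$. Write $Q=\gamma_1\times Q'$. We can fill $\partial Q$ using $\gamma\times Q'$ and a homotopy from $\gamma_1$ to $\gamma$ over $\partial Q'$. This filling misses $(p,q)$ for $q$ interior to $Q'$, a contradiction. Hence every $\gamma_i$ is a segment, and $Q$ is a cube.

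If $Q$ were not essential, then by Lemmas~\ref{lem:support} and~\ref{lem:directions} some subcube would be a face of a $(k+1)$--cube. The other faces would fill its boundary while avoiding its centre.
\end{proof}

\subsection{Chambers}

Let $\sigma$ be an essential orthant at $z$, and let $v$ be one of its directions. Let $\J(v)\in\K_z$ be the complement of the supports of the other directions. It contains the factor $\supp v$, and by essentiality it has no other component. Call $v$ \emph{Euclidean} in $\sigma$ if $\J(v)$ is a line, and \emph{branching} otherwise. A Euclidean direction has support $\J(v)$, and so it has a unique opposite direction with the same support.

The \emph{chamber} of $\sigma$ is the union of the orthants obtained by replacing any set of Euclidean directions by their opposites. These are all essential, and the chamber is a germ of $[0,\infty)^b\times\R^e$. The \emph{panel opposite} a branching direction $v$ is the union of the faces that do not involve $v$. The \emph{Euclidean part} $\{0\}\times\R^e$ is the intersection of the chamber with all its panels.

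Fix a homeomorphism $h:Z\to Z'$ between asymptotic cones of HHGs.

\begin{lemma}\label{lem:chambers}
The map $h$ sends chambers at $z$ to chambers at $h(z)$, and panels to panels. Thus each branching direction $v$ of a chamber $C$ corresponds to a branching direction $v'$ of $hC$. For every chamber $D$ at $z$, we have
\begin{equation}\label{eq:star}
v\subset D\iff v'\subset hD.
\end{equation}
\end{lemma}

\begin{proof}
Consider the germs at $z$ of $k$--discs that contain $z$ in their interior and have only unavoidable interior points. This class is topologically defined. By Lemma~\ref{lem:discs}, it contains the essential $k$--flats, and its members are finite unions of essential $k$--orthants. We claim that the $k$--dimensional chambers are the minimal $k$--dimensional finite intersections of its members.

A disc containing an orthant $\sigma$ contains a second orthant along each facet of $\sigma$. If the omitted direction is Euclidean, there is only one possibility. So the disc contains the chamber of $\sigma$. Conversely, by (E1) and Lemma~\ref{lem:directions}, we can complete $\sigma$ to a balanced essential flat by adding straight directions. The partner of any one branching direction $v$ can be exchanged for a different straight direction with support $\J(v)$. The intersection of the resulting flats is the chamber. This proves the claim, so chambers are preserved.

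If another chamber meets $C$ in dimension $k-1$, then the intersection lies in a panel. Each panel arises in this way, by exchanging the opposite direction for a different straight one with the same support. Thus the panels are the maximal $(k-1)$--dimensional intersections of $C$ with other chambers, and they too are preserved. Finally, $v\subset D$ if and only if $C\cap D$ is not contained in the panel opposite $v$. This gives \eqref{eq:star}.
\end{proof}

\begin{lemma}\label{lem:flats}
If $\Phi$ is a straight, balanced, essential flat at $z$, then so is $h\Phi$. Each branching pair $(v,w)$ of $\Phi$ corresponds to a branching pair $(v',w')$ of $h\Phi$.
\end{lemma}

\begin{proof}
The flat $\Phi$ is a union of $2^b$ chambers with a common Euclidean part. Its $2b$ branching directions are distinguished by which of these chambers contain them. By \eqref{eq:star}, the direction $v'$ does not depend on the chamber of $\Phi$ used to define it. Hence $h\Phi$ is an essential flat with the stated pairs. Its Euclidean pairs are straight and balanced.

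\emph{The image is balanced.} Let $(v,w)$ be a branching pair. By essentiality, $v'$ and $w'$ are not orthogonal. Let $\tau$ consist of one straight direction for each component of $(\supp v')^\perp$. By (E1), $v'$ and $\tau$ span an essential orthant. Write its chamber as $hD$. By \eqref{eq:star}, $D$ contains $v$.

If $v$ is Euclidean in $D$, then $D$ contains $w$, so $hD$ contains $w'$. Non-orthogonal directions of a chamber have the same support, so we are done. Otherwise, let $D_1$ be the chamber obtained from $D$ by exchanging $v$ for $w$. Then $hD_1$ contains $w'$ but not $v'$, and it meets $hD$ in a panel. That panel must be the one opposite $v'$, so $hD_1$ contains $\tau$. No member of $\tau$ has the same support as $w'$, because $w'$ is not orthogonal to $v'$. Thus $w'$ is orthogonal to $\tau$, which means that $\supp w'\subset\supp v'$. By symmetry the supports are equal.

\emph{The image is straight.} Represent $\Phi$ by a product of pairs of straight segments. Its germ at each point near $z$ satisfies our hypotheses. So if $J$ is a short segment representing $v'$, then at each interior point $y$ of $J$ the two directions of $J$ form a pair in a balanced flat. Call their common support $\mathcal S(y)$.

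A neighbourhood of $y$ in $J$ lies in a fibre of $\mathcal S(y)$, so $\mathcal S(y_1)\subset\mathcal S(y)$ for $y_1$ near $y$. Let $\mathcal S$ be a minimal value. The set on which it is attained is open. Each component of that set lies in a single fibre of $\mathcal S$, and so does its closure. An endpoint of the component that is interior to $J$ would therefore also have value $\mathcal S$. Hence $\mathcal S(y)$ is constant, $J$ lies in one fibre of $\mathcal S$, and $J$ is straight.
\end{proof}

A saturated family $\bW\subset\K_z$ supports straight balanced flats at $z$, and these are essential. Their branching directions are exactly those with bushy support. We call them \emph{$\bW$--flats}.

\begin{prop}\label{prop:local}
There is a bijection $\W\mapsto\W'$ between the bushy factors in $\K_z$ and those in $\K_{h(z)}$ with the following property. For each saturated $\bW\subset\K_z$ there is a saturated $\bW'$ such that $h$ sends every $\bW$--flat to a $\bW'$--flat, and the pair with bushy support $\W$ corresponds to the pair with support $\W'$.
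\end{prop}

\begin{proof}
Every straight chamber lies in a straight balanced flat, so $h$ and $h^{-1}$ preserve straight chambers. Let $v$ be a straight direction with bushy support. By (E2), it is a branching direction of a straight chamber, so it has a straight correspondent $v'$. By Lemma~\ref{lem:flats}, exchanging $v$ for other straight directions with the same support gives other correspondents with the same support as $v'$. There are at least three of these in all, so $\supp v'$ is bushy.

Distinct straight directions with bushy support do not lie in exactly the same chambers, since either can be exchanged for another. So \eqref{eq:star} determines $v'$, and $v\mapsto v'$ is a bijection between such directions. It induces the bijection of bushy factors.

Let $\Phi$ be a $\bW$--flat, and let $\bW'$ be the family of supports of $h\Phi$. It consists of the images of the bushy members of $\bW$, together with the lines spanning the image of the Euclidean part. So it does not depend on $\Phi$. Each of these lines is the complement of the other members, by the definition of a Euclidean direction.

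It remains to prove the same for bushy $\W'\in\bW'$. Let $C$ be a chamber of $\Phi$, let $v$ be its direction with support $\W$, and let $u'\ne v'$ be a straight direction with support $\J(v')\supset\W'$. Exchanging $v'$ for $u'$ gives a chamber that shares with $hC$ the panel opposite $v'$. Its preimage contains the corresponding direction $u$ and the panel opposite $v$, but $C$ does not contain $u$. Thus $u$ is orthogonal to that panel, and saturation gives $\supp u\subset\W$.

Let $\tau$ consist of one straight direction for each component of $\W'^\perp$, and write the chamber spanned by $v'$ and $\tau$ as $hD$. The panel of $D$ opposite $v$ is straight and orthogonal to $v$, and hence to $u$. By (E2), it is covered by finitely many chambers containing $u$. By \eqref{eq:star}, each member of $\tau$ lies in a chamber containing $u'$. It does not have the same support as $u'$, so it is orthogonal to $u'$. Thus $\J(v')\subset\W'^{\perp\perp}=\W'$, as required.
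\end{proof}

\subsection{Returning to the group}

Fix constants for axes as in Lemma~\ref{lem:axes}. A \emph{frame} for an ordered saturated family $\bW=(\W_1,\dots,\W_k)$ is a map $\varphi:\R^k\to P_\bW$ obtained by taking the iterated bracket of axes in the $\W_j$. Every point of $P_\bW$ is close to $\varphi(0)$ for some frame $\varphi$.

Say that an ordered saturated family $(\V_1,\dots,\V_k)$ of $G'$ is \emph{$(\epsilon,R)$--adapted} to $\varphi$ if the following hold.
\begin{itemize}
\item $f\varphi([-R,R]^k)$ lies in the $\epsilon R$--neighbourhood of its product region.
\item $\V_j$ is bushy exactly when $\W_j$ is. In that case, the map $t\mapsto\br{f\varphi(t)}{f\varphi(0)}_{\V_j}$ sends $\{t\in[-R,R]^k:t_j=0\}$ to a set of diameter at most $\epsilon R$.
\end{itemize}

Take a sequence of frames $\varphi_n$ and scales $R_n\to\infty$, and form cones based at $\varphi_n(0)$ and $f\varphi_n(0)$. We obtain a bilipschitz embedding $\Phi:\R^k\to Z$ and a bilipschitz homeomorphism $h:Z\to Z'$. The quasiisometry $f$ may vary with $n$ if its constants do not, which accounts for the uniformity in Theorem~\ref{thm:rigid}. By Lemma~\ref{lem:directions}, the germ of $\Phi$ at each point is a $\bW$--flat.

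\begin{lemma}\label{lem:global}
The family $\bW'$ and the factors $\W_j'$ of Proposition~\ref{prop:local} are the same at all points of $\Phi(\R^k)$, and $h\Phi(\R^k)\subset P_{\bW'}$. For bushy $\W_j$, the $\W'_j$--coordinate of $h\Phi(t)$ is an injective function $\gamma_j$ of $t_j$ alone. If $r<s<t$, then $\gamma_j(s)$ separates $\gamma_j(r)$ from $\gamma_j(t)$ in the fibre of $\W'_j$.
\end{lemma}

\begin{proof}
Near each point, the image is a product of pairs of straight segments. So $\bW'$ is locally constant, and hence constant.

Let $\V\in\bW'$ be bushy. Near each of its points, a level set of the $\V$--coordinate of $h\Phi$ coincides with a hyperplane $\{t_j=\text{const}\}$, where $\W_j'=\V$ at that point. The level set is closed, so it contains that whole hyperplane, with the same $j$ throughout. Hyperplanes with different $j$ intersect, so $j$ is the same everywhere.

In the product $P_{\bW'}$ we can now write $h\Phi(t)=(\gamma_1(t_1),\dots,\gamma_b(t_b),\eta(t))$, after reordering, where $\eta(t)\in\R^e$. For fixed $t_1,\dots,t_b$, the map $\eta$ is a bilipschitz embedding $\R^e\to\R^e$, so it is onto. As $h\Phi$ is injective, so is each $\gamma_j$.

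The path $\gamma_j$ leaves $y=\gamma_j(s)$ along two distinct straight directions with support $\V=\W'_j$. Represent one of them by a straight segment $J=I(y,a)$, and let $q=\mu(y,a,\cdot)$ on the fibre $F$. We claim that $q$ is locally constant off $J$. If not, there are $x,x_1\in F$ with $q(x)\ne q(x_1)$ and with $I(x,x_1)$ disjoint from $J$. Then
\[q(x),\quad q(x_1),\quad\mu(x,x_1,q(x_1)),\quad\mu(x,x_1,q(x))\]
is a nondegenerate rectangle in $F$, one of whose sides has support $\V$. This contradicts Lemma~\ref{lem:support}b). Hence $q^{-1}(J\smallsetminus y)$ is open and closed in $F\smallsetminus y$, and it contains just one of the two directions. Injectivity now gives the separation property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regions}]
We begin with two compactness statements.

\emph{Existence.} For each $\epsilon>0$ and all sufficiently large $R$, every frame has an $(\epsilon,R)$--adapted family. Indeed, given a sequence of counterexamples with $R_n\to\infty$, the family $\bW'$ of Lemma~\ref{lem:global} is represented by families that are $\omega$--almost surely adapted.

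\emph{Uniqueness.} Fix a large $L$. There is $\epsilon>0$ such that the following holds for all sufficiently large $R$ and all $R_1\in[R,2R]$. Let $\varphi,\varphi_1$ be frames for $\bW,\bW_1$ with $d(\varphi(0),\varphi_1(0))\le L$, and consider families that are $(\epsilon,R)$--adapted to $\varphi$ and $(\epsilon,R_1)$--adapted to $\varphi_1$. Then the two families assign the same factor to each bushy member of $\bW\cap\bW_1$, and they are equal as sets if $\bW$ and $\bW_1$ are.

To see this, take counterexamples with $\epsilon_n\to0$ and $R_n\to\infty$. The limit $\bV$ of the first families has $h\Phi([-1,1]^k)\subset P_\bV$. A segment in a product moves in just one coordinate, so each member of $\bW'$ lies in a member of $\bV$. By Lemma~\ref{lem:saturated}b), $\bV=\bW'$. The second condition in the definition of an adapted family then forces $\V_j=\W'_j$ for bushy $\W_j$. The same applies to the second families, at the same point of the same cone. This contradicts Proposition~\ref{prop:local}.

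\emph{Parts a) and b).} Fix such an $\epsilon$. Since $P_\bW$ is uniformly coarsely connected, a single family $\bW'$ is adapted to all frames for $\bW$ at all large scales. Using one fixed scale shows that $f(P_\bW)$ lies in a uniform neighbourhood of $P_{\bW'}$. For bushy $\W\in\bW$, the set $P_\bW$ lies near $P_\W$. Comparing $\bW$ with the family that Lemma~\ref{lem:saturated}a) associates with $\W$ shows that $\W'$ is independent of $\bW$.

By uniqueness, the correspondences of Lemma~\ref{lem:global}, in any cone, are the limits of the ones just defined. In cones, the correspondences for $h$ and $h^{-1}$ are mutually inverse. The same therefore holds for $f$ and a quasiinverse. This proves a) and b).

\emph{Axes are sent to axes.} Let $\W_j$ be bushy, write $\V=\W'_j$, and let $\gamma(s)=\br{f\varphi(se_j)}{f\varphi(0)}_\V$, where $e_j$ is the $j$th basis vector. We claim that $\gamma$ is a uniform axis in $\V$. Lemma~\ref{lem:global} describes every rescaled limit of such paths, whatever the basepoints. As these limits are injective, $\gamma$ is a uniform quasigeodesic.

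Next we bound $M=\sup_{s\in[a,b]}d(\gamma(s),I)$, where $I=I(\gamma(a),\gamma(b))$. The argument is that of \cite[Prop.~3.24]{DMS10}. Let $s$ nearly realise $M$, and let $s_\pm$ be the closest points of $[a,b]$ to $s\pm NM$, for a large constant $N$. Using hierarchy paths, join $\gamma(s_\pm)$ to nearest points of $I$, and join those points to each other. The resulting path stays near the fibre and, if $M$ is large, at distance at least $M/2$ from $\gamma(s)$. If $M$ were unbounded, rescaling by $M$ would contradict the separation property.

Thus $\pi_\V\gamma(s)$ is uniformly close to a geodesic from $\pi_\V\gamma(a)$ to $\pi_\V\gamma(b)$ whenever $a\le s\le b$. To prove the claim, it now suffices to show that $d_\V(\gamma(a),\gamma(b))\to\infty$ uniformly as $b-a\to\infty$. Suppose not, apply Lemma~\ref{lem:moves}, and rescale by $b-a$. The interval between the endpoints of the limiting arc then contains two distinct points that differ within a proper subset of $\V$. By the separation property, every monotone arc between those endpoints is the limiting arc, so the interval is that arc. Each of its subsegments contains a direction with support $\V$. This contradiction proves the claim.

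\emph{Part c).} Let $x,y\in P_\bW$ agree on $\W_j$. Choose a tripod in $\W_j$ with origin $x$, and apply $\br{\cdot}y_{\W_j}$ to obtain a tripod with origin close to $y$. The two are at finite Hausdorff distance. By the claim, they give uniform tripods in $\V$ with origins close to $fx$ and $fy$, and these have the same three endpoints in $\partial\C\V$. The endpoints coarsely determine the projection of the origin to $\C\V$, as the centre of an ideal triangle. By Lemma~\ref{lem:axes}b), they also determine its projection to each smaller closed set. So $fx$ and $fy$ agree on $\V$. The converse follows by considering a quasiinverse.
\end{proof}

\end{document}
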